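\documentclass[11pt,a4paper,leqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ave}[1]{\langle #1\rangle}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{spt}}

\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
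\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\title[Entangled dilations and the endpoint Fatou theorem]{Entangled dilations and the endpoint Fatou theorem on symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\allowdisplaybreaks

\begin{abstract}
On a Riemannian symmetric space of rank $r$, the approach to the Furstenberg boundary is described by $r$ independent parameters, which act on a nilpotent group by entangled dilations. For $SL(3,\R)$ these are the Zygmund dilations of the Heisenberg group. By a theorem of Sj\"ogren, Poisson integrals of $L^p$ functions, $p>1$, converge admissibly almost everywhere. We determine the endpoint of this theorem. Convergence holds for all functions in $L(\log L)^{r-1}$, and for $r\ge2$ it fails almost everywhere for some function in any larger Orlicz class. Thus the classical result for the polydisc is valid on every symmetric space of non-compact type. The same holds for every other boundary, with the split rank of its parabolic subgroup in place of $r$. The proof rests on a multiresolution analysis of nilpotent groups in which one logarithm is spent for each parameter but the last, whatever the dimension and the step of the group.
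\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{General background: Fatou theorems and dilation structures}

A Fatou theorem recovers a function almost everywhere as the boundary limit of its Poisson integral. How much integrability this requires depends on the group of dilations that describes the approach to the boundary.

\subsubsection{Classical theory}
In the disc there is one dilation parameter. The Hardy--Littlewood maximal operator is of weak type $(1,1)$, and Poisson integrals of $L^1$ functions converge non-tangentially almost everywhere. The situation is the same on all symmetric spaces of rank one \cite{Kn68,Ko}.

\subsubsection{Product space theory}
In the polydisc $\mathbb D^r$, the $r$ radii may tend to one at unrelated speeds. The relevant maximal operator is the strong one, and the right integrability condition is given by
\begin{equation*}
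  \Phi(t):=t\log^{r-1}(e+t).
\end{equation*}
By the work of Jessen, Marcinkiewicz and Zygmund, convergence holds when $\Phi(|f|)$ is integrable; see \cite{JMZ} and \cite[Chapter XVII]{Zy}. The examples of Saks \cite{Sa} show that no weaker Orlicz condition suffices. The positive result is proved by iteration, with one one-parameter maximal operator for each variable.

\subsubsection{Entangled dilation systems}
When $r$ parameters act on more than $r$ variables, iteration counts the variables rather than the parameters and loses too many logarithms. The basic example is the group of Zygmund dilations
\begin{equation}\label{eq:Zdil}
  (x_1,x_2,x_3)\mapsto(\delta_1x_1,\delta_2x_2,\delta_1\delta_2x_3).
\end{equation}
C\'ordoba \cite{Co} proved, by a covering argument, that the associated maximal operator on $\R^3$ is of weak type $L\log L$. Zygmund's conjecture, that the number of parameters always decides the exponent, is false in its most general form \cite{So}. For recent progress on the Euclidean problem, see Rey \cite{Re} and Martikainen \cite{Ma}.

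Singular integrals adapted to entangled dilations were studied by Ricci--Stein \cite{RS92} and Fefferman--Pipher \cite{FP}. A multiresolution analysis for \eqref{eq:Zdil} was built by Hyt\"onen, Li, Martikainen and Vuorinen \cite{HLMV}, who list the compatibility of \eqref{eq:Zdil} with the Heisenberg group law among the reasons to study these dilations. That non-commutative side of the subject is the topic of this paper.

\subsection{Symmetric spaces; existing results in this setting}\label{ss:sym}

Let $G$ be a connected semisimple Lie group with finite centre and $K$ a maximal compact subgroup. Let $X=G/K$ be the symmetric space, with base point $o=eK$. Fix a proper parabolic subgroup $P$, with Langlands decomposition $P=M_PAN^+$ adapted to $K$, and put
\[
  r:=\dim A .
\]
The main case is that of a minimal $P$. Then $G/P$ is the Furstenberg boundary \cite{Fu}, and $r$ is the rank of $X$. If $\sigma$ is the $K$-invariant probability measure on $G/P$, the Poisson integral of $f\in L^1(\sigma)$ is
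\[
  \calP f(g\cdot o):=\int_{G/P}f(gb)\ud\sigma(b),\qquad g\in G.
\]

Let $\beta_1,\ldots,\beta_r$ be the simple roots of the Lie algebra $\fa$ of $A$ in $\fn^+$, and let $\fa^+:=\{H\in\fa:\beta_i(H)\geq0\text{ for all }i\}$. We write $H\to\infty$ when $\min_i\beta_i(H)\to\infty$; no relation between the numbers $\beta_i(H)$ is imposed. Following Kor\'anyi \cite{Ko}, we say that $\calP f$ \emph{converges admissibly} to $f$ at the point $kP$, $k\in K$, if for every $R>0$
\[
  \lim_{H\to\infty}\ \sup\big\{|\calP f(z)-f(kP)|:\ \dist(z,k\exp(H)\cdot o)\le R\big\}=0 .
\]
The corresponding maximal function is
\[
  \calP^*_Rf(kP):=\sup\big\{|\calP f(z)|:\ H\in\fa^+,\ \dist(z,k\exp(H)\cdot o)\le R\big\}.
\]

Almost everywhere convergence was proved by Knapp--Williamson \cite{KW} for bounded $f$ and by Lindahl \cite{Li} for $f\in L^p$ with $p$ large. After further work by Stein \cite{St83}, Sj\"ogren \cite{Sj} obtained it for all $p>1$. He also showed that $L^1$ suffices when $H$ is restricted to a ray. On nilpotent groups, $L^p$ bounds for multi-parameter maximal operators are due to Christ \cite{Ch92} and Ricci--Stein \cite{RS92}. Endpoint estimates on a direct product of two stratified groups were proved by Cowling, Lee, Li and Pipher \cite{CLLP}.

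The polydisc suggests that the true condition is $f\in L(\log L)^{r-1}$. For $r\geq 2$, we know of no earlier result that reaches this class, apart from products of one-parameter spaces and the two-parameter geometry covered by C\'ordoba's argument.

\subsection{Contributions of this paper}

Our main result settles the endpoint question for all symmetric spaces and all their boundaries. The case $r=1$ is known, and is included because the proof covers it.

\begin{thm}\label{thm:main}
Let $G$, $P$ and $r$ be as above.
\begin{enumerate}[\rm(a)]
\item For all $R,t>0$ and $f\in L^1(\sigma)$ we have
\[
  \sigma(\{\calP_R^*f>t\})\lesssim_{R}\int_{G/P}\Phi\Big(\frac{|f|}{t}\Big)\ud\sigma .
\]
If $f\in L(\log L)^{r-1}(\sigma)$, then $\calP f$ converges admissibly to $f$ almost everywhere.
\item Let $r\ge2$, and let $\Psi\colon[0,\infty)\to[0,\infty)$ be non-decreasing, with $\Psi(0)=0$ and $\liminf_{t\to\infty}\Psi(t)/\Phi(t)=0$. Then there is $0\le f\in L^1(\sigma)$ such that $\int\Psi(f)\ud\sigma<\infty$ and
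\[
  \limsup_{H\to\infty}\calP f(k\exp(H)\cdot o)=\infty\qquad\text{for almost every }k\in K.
\]
\end{enumerate}
\end{thm}

Part (b) is proved in Section \ref{ss:failure}. Part (a) is deduced in Section \ref{sec:endpoint} from a real-variable theorem on the following groups. We write $\N=\{0,1,\ldots\}$, and $e_1,\ldots,e_r$ for the unit vectors of $\R^r$.

\begin{defn}
A connected, simply connected nilpotent Lie group $N$ is \emph{multi-stratified with $r$ parameters} if its Lie algebra has a grading
\[
  \fn=\bigoplus_{\alpha\in\N^r\setminus\{0\}}\fn_\alpha,\qquad[\fn_\alpha,\fn_\beta]\subset\fn_{\alpha+\beta},
\]
such that $\fn_{e_1},\ldots,\fn_{e_r}$ are non-zero and generate $\fn$. For $\lambda\in\R^r$, the dilation $\delta_\lambda$ is the automorphism that multiplies $\fn_\alpha$ by $2^{\alpha\cdot\lambda}$.
\end{defn}

The Heisenberg group with the dilations \eqref{eq:Zdil} is multi-stratified with two parameters; it arises from $G=SL(3,\R)$. The abelian group $\R^3$ with the same dilations is not multi-stratified, and our results say nothing about it.

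Let $B$ be the open unit cube $(-1,1)^{\dim N}$ in exponential coordinates adapted to the grading, and let $B_\lambda:=\delta_\lambda B$. We call a measurable $\calK\colon N\to(0,\infty)$ a \emph{kernel of Poisson type} if, for some $\eps>0$,
\begin{equation}\label{eq:Ptype}
  \calK(bx)\lesssim\calK(x)\quad(b\in B,\ x\in N),\qquad\int_N\calK(x)(1+\|x\|)^\eps\ud x<\infty ,
\end{equation}
where $\|x\|$ is the Euclidean norm of the coordinates. With $\ave{f}_E:=|E|^{-1}\int_Ef$, we put
\[
  Mf(x):=\sup_{\lambda\in\Z^r}\ave{|f|}_{xB_\lambda},\qquad
  M_\calK f(x):=\sup_{\lambda\in\Z^r}\int_N|f(x\,\delta_\lambda y)|\,\calK(y)\ud y .
\]

\begin{thm}\label{thm:nil}
Let $N$ be multi-stratified with $r$ parameters, and let $\calK$ be of Poisson type. Then for all $t>0$ and all measurable $f$,
\[
  |\{Mf>t\}|+|\{M_\calK f>t\}|\lesssim\int_N\Phi\Big(\frac{|f|}{t}\Big)\ud x .
\]
\end{thm}

The same estimate holds for the maximal truncations of a class of $r$-parameter singular integrals on $N$; see Corollary \ref{cor:sio}.

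\subsection{About the proof}

We use no covering lemma. A smooth average at scale $\lambda$ is written as an integral, over the quadrant $\mu\ge\lambda$, of cancellative operators $T_\mu$. If $T_*f$ is the supremum of these integrals over $\lambda$, the central estimate reads
\begin{equation}\label{eq:keyintro}
  \int_{\{Mf\le\Lambda\}}(T_*f)^2\lesssim\Lambda\int_N\Phi(f),\qquad f\ge0,\ \Lambda\ge1 .
\end{equation}
The set $\{Mf>\Lambda\}$ is then absorbed by taking $\Lambda$ large. There are two halves to \eqref{eq:keyintro}.

The first half is a square function estimate on the part of $N\times\R^r$ where the averages of $f$ are at most $\Lambda$. In the Heisenberg group, with $[X,Y]=Z$, cancellation in the central variable appears to involve only one scale. However, the identity $Z=XY-YX$ turns it into cancellation in one parameter followed by cancellation in the other. In general, we resolve a cancellative operator into products of $r$ heat semigroup derivatives, each of which introduces one new parameter. The parameters are then integrated out one at a time, by means of the convexity of $(v,u)\mapsto v^2/u$. This step does not require the semigroups to commute. It refines the classical use of Green's formula for $u^p$; see \cite{St70} and, for the polydisc, \cite{GS}.

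The second half is an $L^2$ maximal inequality for integrals over quadrants. We compare these with iterated one-parameter averages, in the manner of Cotlar's inequality and of Nagel--Stein--Wainger \cite{NSW}. The errors are controlled by a quantitative form of the Mautner phenomenon: a long average in the direction $X$ nearly annihilates derivatives in every direction of the ideal generated by $X$. Its proof uses the smoothing effect of convolution powers, an idea of Christ \cite{Ch85} and Ricci--Stein \cite{RS88}.

Finally, the tails of the Poisson kernel are handled by shifted maximal functions, as in the $L^p$ theory of \cite{St83,Sj}.

\section{Necessary conditions for admissible convergence}

\subsection{Notation on multi-stratified groups}

Fix a basis $X_1,\ldots,X_d$ of $\fn$ with $X_j\in\fn_{\alpha^j}$ and $|\alpha^1|\le\cdots\le|\alpha^d|$. Here $|\alpha|$ is the sum of the absolute values of the entries. The term \emph{basis vector} always refers to this basis. We identify $\exp(\sum_jx_jX_j)$ with $(x_j)\in\R^d$. Then the group law is polynomial, Lebesgue measure is a two-sided Haar measure, and $B=(-1,1)^d=B^{-1}$. We have
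\[
  |B_\lambda|=2^{Q\cdot\lambda}|B|,\qquad Q:=\sum_{j=1}^d\alpha^j,
\]
and all entries of $Q$ are positive.

We put $[r]:=\{1,\ldots,r\}$. Inequalities between vectors are coordinatewise, and a scalar $s$ used as a dilation parameter stands for $(s,\ldots,s)$. Thus $B_\lambda\subset B_\mu$ for $\lambda\le\mu$, and $B_\lambda B_\lambda\subset B_{\lambda+c}$ for a constant $c$. The function
\[
  \rho(x):=1+\max_j|x_j|^{1/|\alpha^j|}
\]
satisfies $\rho(xy)\lesssim\rho(x)+\rho(y)$. Each of $\rho(x)$ and $1+\|x\|$ is dominated by a power of the other, so we may use $\rho$ in \eqref{eq:Ptype}.

Let $\pi(y)f(x):=f(xy)$ and $\pi(g):=\int_Ng(y)\pi(y)\ud y$, so that $\pi(g*h)=\pi(g)\pi(h)$. The same notation is used for measures. Elements of $\fn$, and of its enveloping algebra $U(\fn)$, act as left-invariant differential operators. The algebra $U(\fn)$ is graded by $\N^r$, and the degree of a homogeneous element is called its \emph{weight}. For an operator $T$ we define
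\[
  T_\lambda f:=\big(T(f\circ\delta_\lambda)\big)\circ\delta_{-\lambda}.
\]
This operation respects products and $L^2$ operator norms. We have $\pi(y)_\lambda=\pi(\delta_\lambda y)$, and $D_\lambda=2^{\alpha\cdot\lambda}D$ if $D\in U(\fn)$ has weight $\alpha$. Also $\pi(g)_\lambda=\pi(g_\lambda)$, where $g_\lambda:=2^{-Q\cdot\lambda}g\circ\delta_{-\lambda}$. In particular,
\begin{equation}\label{eq:trivial}
  \|\pi(g)_\lambda f\|_\infty\le2^{-Q\cdot\lambda}\|g\|_\infty\|f\|_1 .
\end{equation}

Implicit constants may depend on the group and on the fixed kernels and differential operators involved.

\subsection{The Poisson kernel}

Return to the setting of Section \ref{ss:sym}. Let $\theta$ be the Cartan involution, and put $N:=\theta N^+$. Let $\fn_\alpha\subset\fn$ be the space on which $\fa$ acts by the weight $-\sum_i\alpha_i\beta_i$. It is standard that the spaces $\fn_{e_i}$ generate $\fn$; see \cite[Section 3.2]{CS}. Hence $N$ is multi-stratified with $r$ parameters, and conjugation by $\exp H$ is the dilation $\delta_{\lambda(H)}$, where
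\[
  \lambda(H)_i:=-\beta_i(H)/\log2 .
\]

The map $x\mapsto xP$ is a diffeomorphism of $N$ onto an open subset of $G/P$ of full measure. In this chart \cite[Section V.6]{Kn86},
\begin{equation}\label{eq:PK}
  \ud\sigma=\calK(x)\ud x,\qquad\calK(x)=\frac{c}{\|\Ad(x)\xi\|}.
\end{equation}
Here $\xi$ is a unit vector spanning the line $\bigwedge^d\fn^+\subset\bigwedge^d\fg$, and the inner product is the $K$-invariant one given by the Killing form and $\theta$. Writing $\tilde f(x):=f(xP)$, we get
\begin{equation}\label{eq:Pchart}
  \calP f(x\exp(H)\cdot o)=\pi(\calK)_{\lambda(H)}\tilde f(x),\qquad x\in N,\ H\in\fa .
\end{equation}
The following facts are classical, and we recall their proofs.

\begin{lem}\label{lem:Poisson}
The kernel \eqref{eq:PK} is of Poisson type. For $f\ge0$ we have
\begin{equation}\label{eq:Harnack}
  \calP f(z)\lesssim_R\calP f(z')\qquad\text{if }\dist(z,z')\le R.
\end{equation}
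If $x$ lies in a fixed compact subset of $N$, and $xP=kP$ with $k\in K$, then
\begin{equation}\label{eq:compare}
  \calP f(k\exp(H)\cdot o)\sim\pi(\calK)_{\lambda(H)}\tilde f(x),\qquad H\in\fa^+ .
\end{equation}
\end{lem}

\begin{proof}
The first condition in \eqref{eq:Ptype} is clear from \eqref{eq:PK}. It gives $\calK(x)\lesssim\int_{Bx}\calK$, so $\calK$ tends to zero at infinity. Thus the polynomial $\calK^{-2}$ tends to infinity. By the Tarski--Seidenberg theorem \cite[Appendix A.2]{Ho}, it follows that $\calK\lesssim\rho^{-\kappa}$ for some $\kappa>0$.

The function $\Delta(k):=\langle\Ad(k)\xi,\xi\rangle$ is real analytic and not identically zero on the compact connected group $K$. Hence $|\Delta|^{-\eta}$ is integrable for some $\eta>0$. For $x\in N$ we have $\langle\Ad(x)\xi,\xi\rangle=1$, because $\Ad(x)\xi-\xi$ is a sum of $\fa$-weight vectors with weights different from that of $\xi$. If $xP=kP$, then $\Ad(k)\xi=\pm\Ad(x)\xi/\|\Ad(x)\xi\|$, and so $|\Delta(k)|=\calK(x)/c$. Consequently
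\[
  \int_N\calK\rho^{\kappa\eta}\lesssim\int_N\calK^{1-\eta}\sim\int_K|\Delta|^{-\eta}<\infty .
\]

The image of $\sigma$ under $g\in G$ is comparable to $\sigma$, uniformly for $g$ in a compact set. This gives \eqref{eq:Harnack}. In the last claim, $p:=k^{-1}x$ lies in a compact subset of $P$. Conjugation by $\exp(-H)$ fixes $M_PA$ and contracts $N^+$, so $\exp(-H)\,p\exp(H)$ stays bounded. Thus $x\exp(H)\cdot o$ and $k\exp(H)\cdot o$ are at a bounded distance, and \eqref{eq:compare} follows from \eqref{eq:Pchart} and \eqref{eq:Harnack}.
\end{proof}

\subsection{Failure of convergence below $L(\log L)^{r-1}$}\label{ss:failure}

We combine the usual staircase example with random rotations, as in \cite{St61}.

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Since $r\ge2$, we may replace $\Psi(t)$ by $\Psi(t)+t$. For $j\ge1$ choose $t_j\ge4j^2$ with $\Psi(t_j)\le4^{-j}\Phi(t_j)$. Put $q_j:=\lfloor\log_2(t_j/j)\rfloor$ and $S_j:=B_{-2q_j}$. Consider the scales
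\[
  \lambda=\nu-2q_j,\qquad\nu\in\N^r,\quad q_j-Q_r<Q\cdot\nu\le q_j .
\]
There are $\gtrsim q_j^{r-1}$ of them, and they satisfy $-2q_j\le\lambda\le-q_j$. For such $\lambda$ and $x\in B_\lambda$, we have $x^{-1}S_j\subset B_{\lambda+c}$. Hence
\begin{equation}\label{eq:large}
  \pi(\calK)_\lambda(t_j1_{S_j})(x)\gtrsim t_j\frac{|S_j|}{|B_\lambda|}\ge t_j2^{-q_j}\ge j .
\end{equation}

Let $E_j$ be the union of these boxes $B_\lambda$. For each $i\in[r]$ pick one coordinate of weight $e_i$. The part of $B_\lambda$ on which this coordinate has modulus at least $2^{\lambda_i-1}$, for every $i$, has measure $2^{-r}|B_\lambda|$. These parts are disjoint for different $\lambda\in\Z^r$. Therefore
\[
  |E_j|\gtrsim q_j^{r-1}2^{q_j}|S_j|\gtrsim j^{-1}\Phi(t_j)|S_j|.
\]
Both sets lie in $B$, where $\sigma$ is comparable to Lebesgue measure. Viewing them as subsets of $G/P$, we get $\Psi(t_j)\sigma(S_j)\lesssim j4^{-j}\sigma(E_j)$.

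Choose independent, uniformly distributed $k_{j,l}\in K$ for $j\geq1$ and $1\le l\le\lceil1/\sigma(E_j)\rceil$. By the Borel--Cantelli lemma and Fubini's theorem, there is an outcome for which almost every point of $G/P$ lies in infinitely many of the sets $k_{j,l}E_j$. Put
\[
  f:=\sup_{j,l}t_j1_{k_{j,l}S_j}.
\]
The sets $k_{j,l}S_j$ have summable measures, so the supremum is attained almost everywhere, and $\int\Psi(f)\ud\sigma\lesssim\sum_jj4^{-j}<\infty$. If $kP\in k_{j,l}E_j$, then \eqref{eq:large}, \eqref{eq:compare} and the $K$-equivariance of $\calP$ give $\calP f(k\exp(H)\cdot o)\gtrsim j$ for some $H$ with $\min_i\beta_i(H)\ge q_j\log2$. Since $q_j\to\infty$, the claim follows.
\end{proof}

\section{Multiresolution analysis on multi-stratified groups}

From now on, $N$ is an arbitrary multi-stratified group with $r$ parameters.

\subsection{Maximal functions on $L^p$}

We recall the bound for the shifted maximal function on the line \cite[p.~78]{St93}. If $J$ is an interval with $J\subset[-a|J|,a|J|]$, $a\ge1$, then
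\begin{equation}\label{eq:shifted}
  \Big\|\sup_{k\in\Z}\frac1{|J|}\int_J|g(\cdot+2^kt)|\ud t\Big\|_{L^p(\R)}\lesssim_p\log(2+a)\|g\|_{L^p(\R)},\qquad1<p<\infty .
\end{equation}
Given a kernel $\calK$ of Poisson type and $s\in\N$, we put
\[
  A_s:=\{2^s\le\rho<2^{s+1}\},\qquad\calK^s:=\calK1_{BA_s}.
\]
Since $\rho\sim2^s$ on $BA_s$, we have $\int\calK^s\lesssim2^{-\eps s}$ for some $\eps>0$. We define $M_{\calK^s}$ in the same way as $M_\calK$.

\begin{lem}\label{lem:Lp}
Let $1<p<\infty$. Then $M$ is bounded on $L^p(N)$, and
\[
  \|M_{\calK^s}f\|_p\lesssim_p(1+s)^d2^{-\eps s}\|f\|_p .
\]
\end{lem}

\begin{proof}
The map $t\mapsto\exp(t_1X_1)\cdots\exp(t_dX_d)$ is a measure preserving polynomial bijection $\R^d\to N$ with a polynomial inverse \cite[Section 1.2]{CG}. Let $R=J_1\times\cdots\times J_d$ be a cube in these coordinates, with each $J_j$ as in \eqref{eq:shifted}. Then $\pi(|R|^{-1}1_R)_\lambda$ is the product of the averages of $\pi(\exp(2^{\alpha^j\cdot\lambda}tX_j))$ over $t\in J_j$. Applying \eqref{eq:shifted} on the integral curves of each $X_j$, we see that the supremum over $\lambda\in\Z^r$ has norm $\lesssim\log^d(2+a)$ on $L^p$. The first claim follows by taking $R\supset B$.

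For the second claim, tile $\R^d$ by cubes of side $2^{-C(s+1)}$, and keep those that meet $BA_s$. The group law is polynomial. So, if $C$ is large, any two points $x,y$ of such a cube satisfy $yx^{-1}\in B$. Hence $\calK$ is essentially constant on each cube, and
\[
  \calK^s\lesssim\sum_R\Big(\int_R\calK\Big)\frac{1_R}{|R|},\qquad\sum_R\int_R\calK\lesssim2^{-\eps s}.
\]
For these cubes we can take $\log(2+a)\lesssim1+s$.
\end{proof}

\subsection{Resolution of averages}

We call $D\in U(\fn)$ \emph{full} if it is homogeneous and all $r$ entries of its weight are positive. For $J\subset\{1,\ldots,d\}$ we write $\partial_J:=\prod_{j\in J}\partial_j$ and $\alpha^J:=\sum_{j\in J}\alpha^j$.

If $X\in\fn$ and $X^R$ is the corresponding right-invariant vector field, then
\begin{equation}\label{eq:parts}
  X\pi(g)=-\pi(X^Rg),\qquad\pi(g)X=-\pi(Xg),\qquad g\in C_c^\infty(N).
\end{equation}

\begin{lem}\label{lem:coord}
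For each $J$ there are finitely many polynomials $p_k,p_k'$, and homogeneous $D_k,D_k'\in U(\fn)$ of weights at least $\alpha^J$, such that
\[
  \pi(\partial_Jg)=\sum_kD_k\pi(p_kg)=\sum_k\pi(p_k'g)D_k',\qquad g\in C_c^\infty(N).
\]
\end{lem}

\begin{proof}
Each $\partial_j$ is a combination of the $X_k^R$ with polynomial coefficients \cite[Section 1.C]{FS}. So $\partial_J$ is a sum of terms $pD^R$, where $p$ is a monomial in the coordinates and $D^R$ is a product of fields $X_k^R$. By homogeneity under the dilations, we need only keep the terms in which the weight of $D^R$ is $\alpha^J$ plus the weight of $p$. Taking transposes and using \eqref{eq:parts} gives the first formula. The second is obtained in the same way from the left-invariant fields.
\end{proof}

\begin{prop}\label{prop:resolution}
There is a real $\varphi\in C_c^\infty(N)$ with $\int\varphi=1$, and a finite sum $T$ of operators $D\pi(g)D'$, with $D,D'$ full and $g\in C_c^\infty(N)$, such that
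\[
  \pi(\varphi)_\lambda f(x)=\int_{\mu\ge\lambda}T_\mu f(x)\ud\mu,\qquad f\in C_c^\infty(N),\ \lambda\in\R^r,\ x\in N .
\]
\end{prop}

\begin{proof}
Let $m$ exceed by two the degrees of all the polynomials in Lemma \ref{lem:coord}. Take a real $\varphi_0\in C_c^\infty(\R)$ with integral one and vanishing moments of orders $1,\ldots,m-1$. Put $\varphi(x):=\prod_j\varphi_0(x_j)$. With $\mathcal E_ig:=\sum_j\alpha^j_i\,\partial_j(x_jg)$, we have $-\partial_{\mu_i}g_\mu=\log2\cdot(\mathcal E_ig)_\mu$. By \eqref{eq:trivial}, we may integrate in each $\mu_i$ up to $+\infty$. This gives the formula with
\[
  T=\pi(\psi),\qquad\psi:=(\log2)^r\mathcal E_1\cdots\mathcal E_r\varphi .
\]

The function $\psi$ is a linear combination of tensor products $\bigotimes_j(\partial_jx_j)^{k_j}\varphi_0$. In each of them, the set $J=\{j:k_j\ge1\}$ is such that all entries of $\alpha^J$ are positive. If $k_j\ge1$, then the moments of orders $0,\ldots,m-1$ of the $j$th factor vanish, so this factor is the $m$th derivative of a test function. Thus it suffices to consider $\pi(\partial_J^mg)$ with $g\in C_c^\infty(N)$.

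By Lemma \ref{lem:coord}, this operator is a sum of terms $D\pi(p\,\partial_J^{m-1}g)$ with $D$ full. Since $\deg p\le m-2$, the Leibniz rule gives $p\,\partial_J^{m-1}g=\partial_Jg'$ with $g'\in C_c^\infty(N)$. Now apply the second formula of Lemma \ref{lem:coord} to $\pi(\partial_Jg')$.
\end{proof}

\subsection{Sub-Laplacians that introduce one parameter}

For $I\subset[r]$ and $i\in[r]\setminus I$, we define
\[
  \fh_{I,i}:=\bigoplus_{\substack{\supp\alpha\subset I\cup\{i\}\\ \alpha_i\ge1}}\fn_\alpha,\qquad
  W_{I,i}:=\bigoplus_{\substack{\supp\alpha\subset I\cup\{i\}\\ \alpha_i=1}}\fn_\alpha,\qquad
  \calL_{I,i}:=-\sum_{X_j\in W_{I,i}}X_j^2 .
\]
Let $\fl_I$ be the Lie algebra generated by the spaces $\fn_{e_j}$, $j\in I$.

\begin{lem}\label{lem:algebra}
\begin{enumerate}[\rm(a)]
\item The space $W_{I,i}$ is the smallest $\operatorname{ad}\fl_I$-invariant subspace containing $\fn_{e_i}$, and it generates $\fh_{I,i}$. Thus $\fh_{I,i}$, graded by $\alpha_i$, is a stratified Lie algebra.
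\item Let $I\ne[r]$, and let $D\in U(\fn)$ be homogeneous, with a weight whose entries outside $I$ are positive. Then $D$ is a finite sum of terms $D'Y$, where $Y$ is a basis vector in $W_{I,i}$ for some $i\notin I$, and $D'$ is homogeneous, with a weight whose entries outside $I\cup\{i\}$ are positive. The index $i$ may depend on the term. The same holds with $YD'$ in place of $D'Y$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $W'$ be the smallest invariant subspace in question, and let $\fh'$ be the Lie algebra that it generates. Then $\fh'$ is also $\operatorname{ad}\fl_I$-invariant, so $\fl_I+\fh'$ is a subalgebra. It contains $\fn_{e_j}$ for all $j\in I\cup\{i\}$, and hence equals $\bigoplus_{\supp\alpha\subset I\cup\{i\}}\fn_\alpha$. Comparing degrees in $\alpha_i$, we get $W'=W_{I,i}$ and $\fh'=\fh_{I,i}$.

(b) The element $D$ is a sum of words whose letters lie in $\bigcup_j\fn_{e_j}$, and each word has a letter with $j\notin I$. Let $Y\in\fn_{e_i}$ be the last such letter. Move it to the right end by using $YZ=ZY+[Y,Z]$ repeatedly. Every letter $Z$ that is passed lies in $\fl_I$, so all the commutators remain in $W_{I,i}$. The statement about $D'$ follows by comparing weights. For the last claim, move the first such letter to the left end.
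\end{proof}

We use the standard facts on the heat kernel of a stratified group \cite[Section 1.G]{FS}. For $\calL=\calL_{I,i}$ we have $e^{-t\calL}=\pi(h_t)$, where $h_t$ is a symmetric probability density on the subgroup $\exp\fh_{I,i}$. The function $h_1$ is a Schwartz function on this subgroup, and $h_{4^st}$ is the image of $h_t$ under $\delta_{se_i}$. In particular, $e^{-t\calL}$ is a symmetric Markov semigroup on $L^2(N)$, and it preserves the Schwartz class of $N$. For $Y\in W_{I,i}$ we have
\begin{equation}\label{eq:scaling}
  (Ye^{-\tau\calL})_{se_i}=2^sYe^{-4^s\tau\calL}.
\end{equation}
Moreover, $Y_\mu$ and $(e^{-\tau\calL})_\mu$ depend only on the entries $\mu_j$ with $j\in I\cup\{i\}$.

\subsection{Resolution of cancellative operators}

Given an ordering $(i_1,\ldots,i_r)$ of $[r]$, we abbreviate $\fh_l$, $W_l$ and $\calL_l$ for the above objects with $I=\{i_1,\ldots,i_{l-1}\}$ and $i=i_l$. For $\tau\in(0,1]^r$ we write $\bar\tau:=\tau_1\cdots\tau_r$.

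\begin{prop}\label{prop:words}
Let $D$ be full and $g\in C_c^\infty(N)$. On the Schwartz class, $\pi(g)D$ is a finite sum of operators of the form
\begin{equation}\label{eq:word}
  \int_{(0,1]^r}\pi(\tilde g)\,(Y_re^{-\tau_r\calL_r})\cdots(Y_1e^{-\tau_1\calL_1})\ud m(\tau).
\end{equation}
Each term has its own ordering of $[r]$, basis vectors $Y_l\in W_l$, function $\tilde g\in C_c^\infty(N)$, and positive measure $m$ with $\int\bar\tau^{-3|Q|-1}\ud m(\tau)<\infty$.
\end{prop}

\begin{proof}
Let $n:=3|Q|+2$. Suppose that $D$ satisfies the assumption of Lemma \ref{lem:algebra}(b) for some $I\neq[r]$. Write $D$ as a sum of terms $D'Y$ with $Y\in W_{I,i}$. To the right of each term insert Taylor's formula
\[
  \operatorname{Id}=\sum_{k=0}^{n-1}\frac{\calL^ke^{-\calL}}{k!}+\int_0^1\frac{\tau^{n-1}\calL^ne^{-\tau\calL}}{(n-1)!}\ud\tau,\qquad\calL=\calL_{I,i}.
\]
Each $Y\calL^k$ is a combination of words in the basis vectors of $W_{I,i}$. Separating the last letter $Y'$, we see that $\pi(g)D$ is a finite sum of terms
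\[
  \int_{(0,1]}\pi(g)D''\,(Y'e^{-\tau\calL})\ud m_0(\tau).
\]
Here $m_0$ is either the point mass at $1$ or $\tau^{n-1}\ud\tau$, and $D''$ is homogeneous, with a weight whose entries outside $I\cup\{i\}$ are positive.

Start from $I=\varnothing$ and repeat this step $r$ times. At the end, the factor $\pi(g)D''$ is of the form $\pi(\tilde g)$ by \eqref{eq:parts}.
\end{proof}

\begin{lem}\label{lem:kernel}
For every ordering of $[r]$ and every $\tau\in(0,1]^r$,
\[
  e^{-\tau_r\calL_r}\cdots e^{-\tau_1\calL_1}=\pi(k_\tau),\qquad0\le k_\tau(x)\lesssim\bar\tau^{-|Q|}\rho(x)^{-|Q|-1}.
\]
\end{lem}

\begin{proof}
We have $\fn=\fh_r\oplus\cdots\oplus\fh_1$, and $\fh_l$ is an ideal in the subalgebra $\fh_l\oplus\cdots\oplus\fh_1$. Thus $N$ is an iterated semidirect product. Each $x\in N$ is uniquely a product $y_r\cdots y_1$ with $y_l\in\exp\fh_l$, and Haar measure is the product measure. So $k_\tau(x)$ is the product of the heat kernels $h_{\tau_l}(y_l)$. By scaling, the $l$th factor is $\lesssim\tau_l^{-|Q|}\rho(y_l)^{-|Q|-1}$. Finally, $\rho(x)\lesssim\prod_l\rho(y_l)$.
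\end{proof}

\section{Truncated square functions}

For $u\ge0$ we define
\[
  w_0(u):=\frac1{(1+u)^3},\qquad w_m(u):=\frac{\log^{m-1}(e+u)}{1+u},\quad m\ge1 .
\]
The next lemma integrates out one parameter, at the price of passing from $w_{m-1}$ to $w_m$. Note that no relation between $u$ and $v$ is assumed.

\begin{lem}\label{lem:step}
Let $\calL=\calL_{I,i}$, and let $Y$ be a basis vector in $W_{I,i}$. Let $v$ and $u\ge0$ be real Schwartz functions, $m\ge1$ and $\tau>0$. Then, uniformly in the entries $\mu_j$ with $j\ne i$,
\[
  \int_\R\int_N\big|(Ye^{-\tau\calL})_\mu v\big|^2\,w_{m-1}\big((e^{-\tau\calL})_\mu u\big)\ud x\ud\mu_i\lesssim_m\frac1\tau\int_Nv^2w_m(u)\ud x .
\]
\end{lem}

\begin{proof}
By dilating $u$ and $v$, we may assume that $\mu_j=0$ for $j\ne i$. Put $v_t:=e^{-t\calL}v$ and $u_t:=e^{-t\calL}u$. By \eqref{eq:scaling} and the substitution $t=4^{\mu_i}\tau$, it suffices to prove
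\begin{equation}\label{eq:step}
  \int_0^\infty\!\!\int_N|Yv_t|^2w_{m-1}(u_t)\ud x\ud t\lesssim\int_Nv^2w_m(u)\ud x .
\end{equation}

For $a\ge1$, direct differentiation gives
\[
  (\partial_t+\calL)\frac{v_t^2}{a+u_t}=-\frac{2}{a+u_t}\sum_{X_j\in W_{I,i}}\Big(X_jv_t-\frac{v_t\,X_ju_t}{a+u_t}\Big)^2 .
\]
Integrate over $N$, where the term with $\calL$ disappears, and then over $t$. With $\xi_a:=Yv_t-v_t\,Yu_t/(a+u_t)$, we obtain
\[
  \int_0^\infty\!\!\int_N\frac{\xi_a^2}{a+u_t}\ud x\ud t\le\int_N\frac{v^2}{a+u}\ud x .
\]
We use this with both $a$ and $2a$. Since $a\,Yv_t=(2a+u_t)\xi_{2a}-(a+u_t)\xi_a$, it follows that
\begin{equation}\label{eq:level}
  \int_0^\infty\!\!\int_N|Yv_t|^2\frac{a^2}{(a+u_t)^3}\ud x\ud t\lesssim\int_N\frac{v^2}{a+u}\ud x .
\end{equation}

For $m=1$, the estimate \eqref{eq:step} is the case $a=1$. For $m\ge2$, take $a=2^l$ in \eqref{eq:level}, multiply by $(1+l)^{m-2}$ and sum over $l\in\N$. It remains to note that
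\[
  \sum_{l\ge0}\frac{(1+l)^{m-2}4^l}{(2^l+u)^3}\gtrsim w_{m-1}(u),\qquad\sum_{l\ge0}\frac{(1+l)^{m-2}}{2^l+u}\lesssim w_m(u).\qedhere
\]
\end{proof}

Given $f\ge0$ and $\Lambda\ge1$, we define the region of controlled averages by
\[
  \Gamma_\Lambda:=\big\{(x,\mu)\in N\times\R^r:\ \ave{f}_{xB_{\mu+s}}\le\Lambda\text{ for all }s\in\N\big\}.
\]

\begin{thm}\label{thm:square}
Let $T=\pi(g)D$, where $D$ is full and $g\in C_c^\infty(N)$. For $0\le f\in C_c^\infty(N)$ and $\Lambda\ge1$ we have
\[
  \iint_{\Gamma_\Lambda}|T_\mu f(x)|^2\ud x\ud\mu\lesssim\Lambda\int_N\Phi(f)\ud x .
\]
\end{thm}

\begin{proof}
Since $\Phi(f/\Lambda)\le\Phi(f)/\Lambda$, we may replace $f$ by $f/\Lambda$ and assume that $\Lambda=1$. By Proposition \ref{prop:words}, we may also replace $T$ by one operator of the form \eqref{eq:word}. For fixed $\tau$, put $v^0=u^0=f$ and
\[
  v^l:=(Y_le^{-\tau_l\calL_l})_\mu v^{l-1},\qquad u^l:=(e^{-\tau_l\calL_l})_\mu u^{l-1},\qquad l=1,\ldots,r .
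\]
These are real Schwartz functions with $u^l\ge0$. As functions of $\mu$, both $v^l$ and $u^l$ depend only on $\mu_{i_1},\ldots,\mu_{i_l}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
  |T_\mu f(x)|^2\lesssim\int\!\!\int_{\supp\tilde g}|v^r(x\,\delta_\mu y)|^2\ud y\ud m(\tau).
\end{equation}

Let $(x,\mu)\in\Gamma_1$ and $y\in\supp\tilde g$. Lemma \ref{lem:kernel} gives
\[
  u^r(x\,\delta_\mu y)=\int_Nf(x\,\delta_\mu y')k_\tau(y^{-1}y')\ud y'
  \lesssim\bar\tau^{-|Q|}\sum_{s\ge0}2^{-s}\ave{f}_{xB_{\mu+s}}\lesssim\bar\tau^{-|Q|}.
\]
So we may insert the factor $\bar\tau^{-3|Q|}w_0(u^r(x\,\delta_\mu y))\gtrsim1$ into \eqref{eq:CS}. We integrate over $\Gamma_1$, enlarge the domain to $N\times\R^r$, and use the right invariance of Haar measure. This yields
\[
  \iint_{\Gamma_1}|T_\mu f|^2\lesssim\int\bar\tau^{-3|Q|}\int_{\R^r}\int_N|v^r|^2w_0(u^r)\ud x\ud\mu\ud m(\tau).
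\]

Since $v^{l-1}$ and $u^{l-1}$ do not depend on $\mu_{i_l}$, Lemma \ref{lem:step} shows that
\[
  \int_\R\int_N|v^l|^2w_{r-l}(u^l)\ud x\ud\mu_{i_l}\lesssim\frac1{\tau_l}\int_N|v^{l-1}|^2w_{r-l+1}(u^{l-1})\ud x .
\]
We apply this for $l=r,r-1,\ldots,1$ and arrive at the bound
\[
  \int\bar\tau^{-3|Q|-1}\ud m(\tau)\int_Nf^2w_r(f)\ud x\lesssim\int_N\Phi(f)\ud x .\qedhere
\]
\end{proof}

\section{Maximal integrals over quadrants}

For $i\in[r]$, let $L_i:=\calL_{\varnothing,i}$ be the sub-Laplacian of the subgroup generated by $\fn_{e_i}$. Then $(L_i)_\mu=4^{\mu_i}L_i$. For $s\in\R$ we define
\[
  R_i(s):=1_{\{s\le0\}}\operatorname{Id}-e^{-4^sL_i},\qquad S_i(s):=4^sL_ie^{-4^sL_i}.
\]
These are contractions on $L^2(N)$. Operators with different indices $i$ need not commute. The following decay estimate is proved in Section \ref{sec:decay}.

\begin{prop}\label{prop:decay}
Let $T=D\pi(g)$, where $D$ is full and $g\in C_c^\infty(N)$. There is $\eps>0$ such that, for every ordering $(i_1,\ldots,i_r)$ of $[r]$, all $s\in\R^r$ and all choices $O_l\in\{R_{i_l}(s_l),S_{i_l}(s_l)\}$,
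\[
  \|O_r\cdots O_1T\|_{L^2\to L^2}\lesssim2^{-\eps|s|}.
\]
\end{prop}

\begin{thm}\label{thm:quadrant}
Let $T$ be as in Proposition \ref{prop:decay}. For every $F\in L^2(N\times\R^r)$, with $F_\mu:=F(\cdot,\mu)$, we have
\[
  \Big\|\sup_{\lambda\in\Z^r}\Big|\int_{\mu\ge\lambda}T_\mu F_\mu\ud\mu\Big|\,\Big\|_2^2\lesssim\int_{\R^r}\|F_\mu\|_2^2\ud\mu .
\]
\end{thm}

\begin{proof}
Since $\|T_\mu F_\mu\|_\infty\lesssim2^{-Q\cdot\mu/2}\|F_\mu\|_2$, the integrals converge absolutely. By Fatou's lemma, we may assume that $F_\mu=0$ for large $|\mu|$. For $I\subset[r]$ and $\lambda\in\Z^I$ we put
\begin{align*}
  V_I(\lambda)&:=\int\prod_{i\in I}1_{\{\mu_i\ge\lambda_i\}}\,T_\mu F_\mu\ud\mu,\\
  E_I(\lambda)&:=\int\prod_{i\in I}\big(1_{\{\mu_i\ge\lambda_i\}}-e^{-4^{\lambda_i}L_i}\big)\,T_\mu F_\mu\ud\mu,
\end{align*}
where the factors are arranged by increasing $i$.

We first claim that
\begin{equation}\label{eq:error}
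  \sum_{\lambda\in\Z^I}\|E_I(\lambda)\|_2^2\lesssim\int\|F_\mu\|_2^2\ud\mu .
\end{equation}
The operator $L_j$ is injective on $L^2(N)$, because $e^{-tL_j}\to0$ weakly as $t\to\infty$. Hence the spectral theorem gives $\|h\|_2^2\lesssim\sum_{k\in\Z}\|S_j(k)h\|_2^2$ for $h\in L^2(N)$. We apply this successively for each $j\notin I$, and call the new summation index $\lambda_j$. Observe that
\[
  1_{\{\mu_i\ge\lambda_i\}}-e^{-4^{\lambda_i}L_i}=\big(R_i(\lambda_i-\mu_i)\big)_\mu,\qquad S_j(\lambda_j)=\big(S_j(\lambda_j-\mu_j)\big)_\mu .
\]
So the operator that now acts on $F_\mu$ is a dilate of a product as in Proposition \ref{prop:decay}. Thus the left side of \eqref{eq:error} is dominated by
\[
  \sum_{\lambda\in\Z^r}\Big(\int2^{-\eps|\lambda-\mu|}\|F_\mu\|_2\ud\mu\Big)^2\lesssim\int\|F_\mu\|_2^2\ud\mu,
\]
which proves the claim.

Expanding the product in $E_I$, we get
\[
  V_I(\lambda)=E_I(\lambda)-\sum_{\varnothing\ne J\subset I}(-1)^{\#J}\Big(\prod_{i\in J}e^{-4^{\lambda_i}L_i}\Big)V_{I\setminus J}(\lambda).
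\]
The maximal operators $h\mapsto\sup_{k\in\Z}e^{-4^kL_i}|h|$ are bounded on $L^2(N)$, by Stein's maximal theorem for symmetric Markov semigroups \cite[Chapter III]{St70}. Therefore
\[
  \big\|\sup_\lambda|V_I(\lambda)|\big\|_2\lesssim\Big(\sum_\lambda\|E_I(\lambda)\|_2^2\Big)^{1/2}+\sum_{I'\subsetneq I}\big\|\sup_\lambda|V_{I'}(\lambda)|\big\|_2 .
\]
Induction on $\#I$, together with \eqref{eq:error}, gives the result for $I=[r]$.
\end{proof}

\section{The endpoint theorems}\label{sec:endpoint}

\subsection{The central estimate}

Let $T$ be a finite sum of operators $D\pi(g)D'$, with $D,D'$ full and $g\in C_c^\infty(N)$. Given a measurable function $b$ on $\R^r$ with $|b|\le1$, we define
\begin{equation}\label{eq:Tstar}
  T_*f:=\sup_{\lambda\in\Z^r}\Big|\int_{\mu\ge\lambda}b(\mu)T_\mu f\ud\mu\Big| .
\end{equation}

\begin{prop}\label{prop:key}
For $0\le f\in C_c^\infty(N)$ and $\Lambda\ge1$ we have
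\[
  \int_{\{Mf\le\Lambda\}}(T_*f)^2\ud x\lesssim\Lambda\int_N\Phi(f)\ud x .
\]
\end{prop}

\begin{proof}
By the theorem of Dixmier--Malliavin \cite{DM}, every function in $C_c^\infty(N)$ is a finite sum of convolutions of two such functions. So we may assume that $T=T''T'$, where $T''=D\pi(g'')$ and $T'=\pi(g')D'$.

The value $T''_\mu h(x)$ depends only on the restriction of $h$ to $xB_{\mu+c}$, for a fixed $c$. If $y\in xB_{\mu+c}$ and $s\in\N$, then $yB_{\mu+s}$ is contained in a set $xB_\nu$ of comparable measure, with $\nu\in\Z^r$. Hence there is a constant $C\geq1$ such that $Mf(x)\le\Lambda$ implies $(y,\mu)\in\Gamma_{C\Lambda}$ for all $\mu\in\R^r$ and all $y\in xB_{\mu+c}$. For such $x$ we thus have
\[
  b(\mu)T_\mu f(x)=T''_\mu F_\mu(x),\qquad F_\mu(y):=b(\mu)1_{\Gamma_{C\Lambda}}(y,\mu)\,T'_\mu f(y).
\]
Now apply Theorem \ref{thm:quadrant} to $T''$ and Theorem \ref{thm:square} to $T'$.
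\end{proof}

\subsection{Maximal functions}

Let $\varphi$ be as in Proposition \ref{prop:resolution}, and put $M^\varphi f:=\sup_{\lambda\in\Z^r}|\pi(\varphi)_\lambda f|$. Since $\varphi$ changes sign, we need the following comparison.

\begin{lem}\label{lem:compare}
There are $c_0>0$ and $C_0\ge1$ such that
\[
  |\{Mf>1\}|\le C_0|\{M^\varphi f>c_0\}|,\qquad0\le f\in C_c^\infty(N).
\]
\end{lem}

\begin{proof}
Let $Mf(x)>1$. The averages $\ave{f}_{xB_{\lambda+s}}$ tend to zero as $s\to\infty$. So there is $\lambda\in\Z^r$ with $\ave{f}_{xB_\lambda}>1$ and $\ave{f}_{xB_{\lambda+s}}\le1$ for all integers $s\ge1$. After a left translation and a dilation, we may assume that $x=e$ and $\lambda=0$.

Fix $\eta\in C_c^\infty(B_1)$ with $1_B\le\eta\le1$. As $s\to\infty$, the functions $\eta*\varphi_{-s}$ converge uniformly to $\eta$, with supports in a fixed box $B_c$. Moreover, $\int_{B_c}f\lesssim1$. Hence there is $s\in\N$, independent of $f$, such that
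\[
  \int_N\eta\cdot\pi(\varphi)_{-s}f=\int_N(\eta*\varphi_{-s})f\ge\int_N\eta f-\frac{|B|}2\ge\frac{|B|}2 .
\]
For this $s$ we also have $|\pi(\varphi)_{-s}f|\lesssim1$ on $B_1$. It follows that $M^\varphi f>c_0$ on a fixed proportion of $B_1$, if $c_0$ is small.

Thus $M1_{\{M^\varphi f>c_0\}}\gtrsim1$ on $\{Mf>1\}$. We conclude by the $L^2$ boundedness of $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nil} for $M$]
Let $0\le f\in C_c^\infty(N)$, and put $\omega(t):=|\{Mf>t\}|$. By Proposition \ref{prop:resolution}, $M^\varphi f$ is of the form \eqref{eq:Tstar} with $b=1$. Lemma \ref{lem:compare}, Proposition \ref{prop:key} and Chebyshev's inequality give
\[
  \omega(1)\le C_0\,\omega(\Lambda)+C\Lambda\int_N\Phi(f),\qquad\Lambda\ge1 .
\]
We take $\Lambda=2C_0$ and apply this to $f/t$ with $t\ge1$. Since $\Phi(f/t)\le\Phi(f)/t$, we get
\[
  t\,\omega(t)\le\tfrac12\,(\Lambda t)\,\omega(\Lambda t)+C\Lambda\int_N\Phi(f).
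\]
The quantity $\sup_{t\ge1}t\,\omega(t)$ is finite, because $Mf\in L^2$. Absorbing it, we obtain
\begin{equation}\label{eq:weakM}
  |\{Mf>t\}|\lesssim\frac1t\int_N\Phi(f),\qquad t\ge1 .
\end{equation}

If $f_k\to f$ in $L^1$, then $Mf\le\liminf_kMf_k$. Hence mollification extends \eqref{eq:weakM} to bounded $f\geq0$ with compact support, and monotone convergence extends it to all $f\ge0$. The theorem is the case $t=1$ of \eqref{eq:weakM}, applied to $|f|$ divided by the given level.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nil} for $M_\calK$]
Let $f\ge0$, and recall $A_s$ and $\calK^s$ from Lemma \ref{lem:Lp}. Choose an integer $n$ so large that $B^s:=B_{-n(s+1)}$ satisfies $yB^sy^{-1}\subset B$ for all $s\in\N$ and $y\in A_s$. For $y\in A_s$ and $z\in B^s$ we then have $yz^{-1}\in By$, so that $\calK(y)\lesssim\calK^s(yz^{-1})$. Averaging over $z$ gives $\calK1_{A_s}\lesssim\calK^s*(|B^s|^{-1}1_{B^s})$. Therefore
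\begin{equation}\label{eq:tails}
  \pi(\calK)_\lambda f(x)\lesssim\sum_{s\ge0}\int_N\ave{f}_{x(\delta_\lambda y)B_{\lambda-n(s+1)}}\,\calK^s(y)\ud y,\qquad\lambda\in\Z^r .
\end{equation}

Suppose that $Mf(x)\le1$. The average in \eqref{eq:tails} is at most $Mf(x\,\delta_\lambda y)$. It is also at most $2^{C_1(s+1)}$ for a constant $C_1$, since it is taken over a subset of $xB_{\lambda+s+c}$. Hence
\[
  M_\calK f(x)\lesssim1+\sum_{s\ge0}M_{\calK^s}G_s(x),\qquad G_s:=\min\{Mf,2^{C_1(s+1)}\}1_{\{Mf>1\}}.
\]
By \eqref{eq:weakM}, for $p>1$ we have $\|G_s\|_p^p\lesssim_p2^{C_1(s+1)(p-1)}\int\Phi(f)$. Fix $p>1$ with $C_1(p-1)<\eps$, where $\eps$ is as in Lemma \ref{lem:Lp}. That lemma gives
\[
  \Big\|\sum_{s\ge0}M_{\calK^s}G_s\Big\|_p\lesssim\sum_{s\ge0}(1+s)^d2^{-\eps s}2^{C_1s(p-1)}\Big(\int_N\Phi(f)\Big)^{1/p}\lesssim\Big(\int_N\Phi(f)\Big)^{1/p}.
\]
By Chebyshev's inequality and \eqref{eq:weakM}, we get $|\{M_\calK f>C\}|\lesssim\int\Phi(f)$ for a constant $C$. Since $\Phi$ is doubling, the theorem follows by homogeneity.
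\end{proof}

\begin{cor}\label{cor:sio}
The maximal singular integrals \eqref{eq:Tstar} satisfy
\[
  |\{T_*f>t\}|\lesssim\int_N\Phi\Big(\frac{|f|}t\Big),\qquad f\in L^1(N),\ t>0 .
\]
\end{cor}

\begin{proof}
For $0\le f\in C_c^\infty(N)$ and $t=1$, combine Proposition \ref{prop:key} for $\Lambda=1$ with Theorem \ref{thm:nil}. By \eqref{eq:trivial}, each integral in \eqref{eq:Tstar} is a bounded operator from $L^1$ to $L^\infty$. So the estimate extends to all $0\le f\in L^1$ by approximation. The general case follows by sublinearity and homogeneity.
\end{proof}

On the Heisenberg group we may take both $D$ and $D'$ to be the central vector field. Then the corollary applies to the kernels $\int b(\mu)\psi_\mu\ud\mu$, built with the Zygmund dilations, for any $\psi\in C_c^\infty$ with two vanishing moments in $x_3$.

\subsection{Poisson integrals}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
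For the maximal inequality we may assume that $f\ge0$. By \eqref{eq:Harnack}, it suffices to consider the points $z=k\exp(H)\cdot o$ with $H\in\fa^+$ and $\lambda(H)\in\Z^r$. Let $\Omega\subset N$ be compact. Then \eqref{eq:compare} gives $\calP_R^*f(xP)\lesssim M_\calK\tilde f(x)$ for $x\in\Omega$. On $\Omega$, the measure $\sigma$ is comparable to Lebesgue measure. So Lemma \ref{lem:Poisson} and Theorem \ref{thm:nil} show that
\begin{equation}\label{eq:local}
  \sigma\big(\Omega P\cap\{\calP^*_R(f1_{\Omega P})>t\}\big)\lesssim\int_{G/P}\Phi(f/t)\ud\sigma .
\end{equation}
By $K$-equivariance, the same holds with $k\Omega P$ in place of $\Omega P$, for every $k\in K$.

A given point of $G/P$ lies in the open set $kNP$ for almost every $k\in K$. Hence any two points lie in a common set $kNP$. By the compactness of $G/P\times G/P$, there is a finite partition of $G/P$ into Borel sets $U_j$ such that each union $U_i\cup U_j$ is contained in some $k\Omega P$, with $\Omega\subset N$ compact. We split $f=\sum_jf1_{U_j}$ and estimate $\calP_R^*(f1_{U_j})$ on each $U_i$ by \eqref{eq:local}. This proves the maximal inequality.

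If $f$ is continuous, then by \eqref{eq:Harnack}, for $\dist(z,k\exp(H)\cdot o)\le R$,
\[
  |\calP f(z)-f(kP)|\lesssim_R\int_N\big|f\big(k(\delta_{\lambda(H)}y)P\big)-f(kP)\big|\,\calK(y)\ud y .
\]
The right side tends to zero as $H\to\infty$, by dominated convergence. For a general $f\in L(\log L)^{r-1}$, choose continuous $f_j$ such that $\int\Phi(|f-f_j|/t)\ud\sigma\to0$ for every $t>0$. The upper limit in the definition of admissible convergence is at most $\calP_R^*(f-f_j)+|f-f_j|$, and this tends to zero in measure. So the upper limit vanishes almost everywhere, simultaneously for all integers $R\geq1$.
\end{proof}

\section{Estimates of the decay}\label{sec:decay}

It remains to prove Proposition \ref{prop:decay}. Let $\|v\|_{(k)}$ be the sum of the norms $\|Dv\|_2$ over all words $D$ of length at most $k$ in the basis vectors, including the empty word. We call $v$ \emph{smooth} if all these norms are finite. For $i\in[r]$ we consider the ideal and the complementary subalgebra
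\[
  \mathfrak j_i:=\bigoplus_{\alpha_i\ge1}\fn_\alpha=\fh_{[r]\setminus\{i\},i},\qquad
  \fl:=\bigoplus_{\alpha_i=0}\fn_\alpha=\fl_{[r]\setminus\{i\}} .
\]

\begin{lem}[Long averages]\label{lem:Mautner}
There is $\eps>0$ such that, for every basis vector $Y\in\mathfrak j_i$ and every smooth $v$,
\[
  \|e^{-tL_i}Yv\|_2\lesssim t^{-\eps}\|v\|_{(2)},\qquad t\ge1 .
\]
\end{lem}

\begin{proof}
Assume that $\|v\|_{(2)}=1$, and put $w:=Yv$. Let $\chi$ be a Gaussian probability density on $\exp\fl$, and define the positive self-adjoint contraction
\[
  U_t:=\int_{\exp\fl}\chi(y)\,\pi(y)e^{-2tL_i}\pi(y)^{-1}\ud y .
\]
(If $r=1$, then $\fl=0$ and $U_t=e^{-2tL_i}$.) Since $\|\pi(y)^{-1}w-w\|_2\lesssim\|y\|$, we have
\[
  \|e^{-tL_i}w\|_2^2\lesssim\|y\|^2+\|e^{-tL_i}\pi(y)^{-1}w\|_2^2 .
\]
Average this over $\|y\|<\eta$, where $0<\eta\le1$. Then use H\"older's inequality for the spectral measure of $U_t$ at $w$, which has mass at most one. For every integer $m\ge1$ we get
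\[
  \|e^{-tL_i}w\|_2^2\lesssim\eta^2+\eta^{-d}\langle U_tw,w\rangle\le\eta^2+\eta^{-d}\|U_t^mw\|_2^{1/m}.
\]
We will take $\eta$ to be a small negative power of $t$. So it suffices to show that $\|U_t^mYv\|_2\lesssim t^{-\eps'}$ for some $m$ and some $\eps'>0$.

Let $N_i:=\exp\fh_{\varnothing,i}$ be the subgroup that carries the heat kernel $h_t$ of $L_i$. Write $t=4^s$ and $\delta:=\delta_{se_i}$. This dilation fixes $\exp\fl$ pointwise, and it maps $h_2$ to $h_{2t}$. Therefore
\[
  U_t^m=\int\omega(z)\,\pi(\delta\Theta(z))\ud z,\qquad z=(y_a,x_a)_{a=1}^m\in(\exp\fl\times N_i)^m,
\]
where
\[
  \omega(z):=\prod_{a=1}^m\chi(y_a)h_2(x_a),\qquad\Theta(z):=(y_1x_1y_1^{-1})\cdots(y_mx_my_m^{-1})\in\exp\mathfrak j_i .
\]
In exponential coordinates, $\omega$ is a Schwartz function and $\Theta$ is a polynomial map. Neither depends on $t$.

The span of the vectors $\Ad(y)X$, with $y\in\exp\fl$ and $X\in\fn_{e_i}$, is $\operatorname{ad}\fl$-invariant. By Lemma \ref{lem:algebra}(a), these vectors generate $\mathfrak j_i$. So the subgroups $yN_iy^{-1}$ generate $\exp\mathfrak j_i$, which is therefore the union of the images of $\Theta$ over all $m$. One of these images has positive measure. For this $m$, Sard's theorem shows that $\Theta$ is a submersion at some point.

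Express the differential of $\Theta$ in the left-invariant frame of $\exp\mathfrak j_i$. This gives a matrix of polynomials with a maximal minor $J\not\equiv0$. By Cramer's rule, there is a polynomial vector field $\Xi$ on the parameter space that the differential of $\Theta$ maps to $J\cdot Y$. If $\alpha$ is the weight of $Y$, then $\alpha_i\ge1$ and
\begin{equation}\label{eq:Xi}
  \Xi\big[\pi(\delta\Theta(z))v\big]=2^{s\alpha_i}J(z)\,\pi(\delta\Theta(z))Yv .
\end{equation}

Let $\zeta\colon\R\to[0,1]$ be smooth, with $\zeta=0$ on $[-1,1]$ and $\zeta=1$ outside $[-2,2]$. For $0<\kappa\le1$, split $\omega=\omega\,\zeta(J/\kappa)+\omega\,(1-\zeta(J/\kappa))$. In the first part, we use \eqref{eq:Xi} and integrate by parts. In the second part, we use the standard sublevel estimate for a non-zero polynomial, which gives $\int_{\{|J|\le2\kappa\}}\omega\lesssim\kappa^c$ for some $c>0$. Altogether,
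\[
  \|U_t^mYv\|_2\lesssim2^{-s}\int\Big|\operatorname{div}\Big(\frac{\omega\,\zeta(J/\kappa)}{J}\,\Xi\Big)\Big|\ud z+\kappa^c\lesssim t^{-1/2}\kappa^{-2}+\kappa^c .
\]
The choice $\kappa=t^{-1/8}$ completes the proof.
\end{proof}

\begin{lem}[One factor]\label{lem:one}
There is $\eps_0>0$ such that, for every $Y\in\mathfrak j_i$, every smooth $v$, all $s\in\R$ and $O\in\{R_i(s),S_i(s)\}$,
\[
  \|OYv\|_2\lesssim2^{-\eps_0|s|}\|Y\|\,\|v\|_{(3)} .
\]
\end{lem}

\begin{proof}
We may assume that $Y$ is a basis vector. If $s\le0$, the spectral theorem gives $\|OYv\|_2\le4^s\|L_iYv\|_2$. If $s>0$, it gives $\|OYv\|_2\lesssim\|e^{-4^sL_i/2}Yv\|_2$. This is bounded when $4^s<2$, and otherwise Lemma \ref{lem:Mautner} applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:decay}]
We first show that, for each $m\in[r]$,
\begin{equation}\label{eq:hier}
  \|O_r\cdots O_1T\|_{L^2\to L^2}\lesssim2^{-\eps_0|s_m|+C(|s_1|+\cdots+|s_{m-1}|)}.
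\end{equation}
The factors $O_l$ with $l>m$ are contractions, and we discard them.

Each $O_l$ equals $\pi(\nu_l)$ for a signed measure $\nu_l$. This measure is the image under $\delta_{s_le_{i_l}}$ of a fixed Schwartz density on a subgroup, possibly plus the point mass at the identity. Hence $O_{m-1}\cdots O_1=\pi(\nu)$, where for every $A>0$
\begin{equation}\label{eq:moments}
  \int_N\rho^A\ud|\nu|\lesssim_A2^{A(|s_1|+\cdots+|s_{m-1}|)}.
\end{equation}

Let $i=i_m$. By Lemma \ref{lem:algebra}(b) with $I=[r]\setminus\{i\}$, we may assume that $D=YD'$ with $Y\in\mathfrak j_i$. For $F\in L^2(N)$ and $x\in N$ we have
\[
  \pi(x)TF=(\Ad(x)Y)\,v_x,\qquad v_x:=\pi(x)D'\pi(g)F .
\]
Here $\Ad(x)Y\in\mathfrak j_i$, since $\mathfrak j_i$ is an ideal. The entries of $\Ad(x)^{\pm1}$ are polynomials in $x$, and $X\pi(x)=\pi(x)\Ad(x^{-1})X$ for $X\in\fn$. Together with \eqref{eq:parts}, this gives
\[
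  \|\Ad(x)Y\|\,\|v_x\|_{(3)}\lesssim\rho(x)^C\|F\|_2 .
\]
By Lemma \ref{lem:one}, $\|O_m\pi(x)TF\|_2\lesssim2^{-\eps_0|s_m|}\rho(x)^C\|F\|_2$. Integrating against $\nu$ and using \eqref{eq:moments}, we obtain \eqref{eq:hier}.

Finally, we take the geometric mean of the $r$ estimates \eqref{eq:hier}, with exponents $\vartheta_m$ proportional to $\kappa^m$ and summing to one. In the resulting power of $2$, the coefficient of $|s_l|$ is $-\eps_0\vartheta_l+C\sum_{m>l}\vartheta_m$. If $\kappa>0$ is small enough, this is at most $-\eps_0\vartheta_l/2$ for every $l$. The proposition follows.
\end{proof}

\end{document}
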